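# Absolute continuity of the Steklov and Laplace spectra on universal covers of compact surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact surface of negative Euler characteristic with an arbitrary smooth metric. We prove that the Dirichlet-to-Neumann operator, the Laplacian, and every smooth real periodic Schrödinger operator on the universal cover of $M$ have purely absolutely continuous spectrum and locally bounded density of states. In any dimension, we show that each eigenvalue of a normal cover is an eigenvalue of the compact base, provided the deck group embeds in a right-angled Artin group.

## 1. Introduction

Let $M$ be a compact connected Riemannian manifold, possibly with boundary, and let $X\to M$ be a normal covering with deck group $\Gamma$. Brooks [Br] related the bottom of the Laplace spectrum of the universal cover to amenability of $\Gamma$. Polymerakis [Po] defined the Dirichlet-to-Neumann operator of $X$, and proved that its spectrum contains the Steklov spectrum of $M$ exactly when $\Gamma$ is amenable. These results concern the spectrum as a set. We determine its *type* for universal covers of surfaces with nonamenable fundamental group.

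Fix real functions $V\in C^\infty(M)$ and $\beta\in C^\infty(\partial M)$, and a union $\partial_DM$ of boundary components. On $M$ or $X$, let $H^1_D$ consist of the $H^1$ functions vanishing over $\partial_DM$, and set
$$q(u,w)=\int\langle du,dw\rangle+\int Vuw+\int_{\partial}\beta uw .$$
We treat two self-adjoint operators $H$ on $L^2(X,m)$ together.

* **(L)** The measure $m$ is the volume, and $H=\Delta+V$ is the operator of $q$ on $H^1_D(X)$. This includes closed $M$, and Dirichlet, Neumann and Robin conditions.
* **(S)** Here $\partial M\ne\emptyset$, $\partial_DM=\emptyset$ and $V=\beta=0$. The measure $m$ is the boundary measure, and $H$ is the Dirichlet-to-Neumann operator of [Po]. Its form domain consists of the traces of harmonic functions in $H^1(X)$, which we identify with those functions.

In both cases
$$q(u,w)=\int_X (Hu)\,w\,dm\qquad(u\in\operatorname{Dom}H,\ w\in H^1_D(X)).\tag{1.1}$$
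Let $P_I$ be the spectral projections of $H$ and let $\mathcal F$ be a bounded fundamental domain. The *density of states* is the measure $N(I)=\operatorname{Tr}(1_{\mathcal F}P_I1_{\mathcal F})$.

**Theorem A.** *Let $M$ be a compact surface with $\chi(M)<0$ and let $X$ be its universal cover. In both cases (L) and (S), for each $\Lambda$ there is $C$ such that*
$$N(I)\le C|I|\quad\text{for all intervals } I\subset[-\Lambda,\Lambda].\tag{1.2}$$
*Consequently $H$ has purely absolutely continuous spectrum.*

The last assertion follows from (1.2), because $N(I)=0$ forces $P_I=0$ by $\Gamma$-invariance. There is no curvature, smallness or genericity hypothesis. In particular, Theorem A covers all smooth metrics and real potentials on the hyperbolic plane that are invariant under a cocompact Fuchsian group.

One step of the proof works in every dimension. It gives an inclusion in the opposite direction to that of [Po].

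**Theorem B.** *Let $M$ have any dimension, and suppose that $\Gamma$ embeds in a right-angled Artin group. In both cases (L) and (S), every $L^2$ eigenvalue of $H$ on $X$ is an eigenvalue of the corresponding operator on $M$.*

### Previous results

For $\Gamma=\mathbb Z^d$, absolute continuity is proved by Floquet theory and Thomas's complex quasi-momenta [Th]. This handles arbitrary smooth periodic metrics on $\mathbb R^2$ [Mo]; see the survey [Ku]. Kobayashi, Ono and Sunada [KOS] showed that periodic Laplacians on manifolds can have eigenvalues.

For nonabelian groups with the Kadison property, Sunada [Su] and Brüning–Sunada [BS] proved that the spectrum is a locally finite union of possibly degenerate intervals. This leaves its type undetermined. Continuity or absolute continuity is known under convexity or curvature hypotheses [Xa, DG]. Ballmann, Mukherjee and Polymerakis [BMP] proved absolute continuity for homogeneous and for asymptotically harmonic Hadamard manifolds. To my knowledge, even the absence of eigenvalues in Theorem A was not known, in either case.

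For discrete operators, periodic Jacobi matrices on trees have no singular continuous spectrum [ABS]. The analogue of Theorem B for universal covers of finite graphs is in [BGM, ACSY]. For adjacency operators of surface groups, Bordenave [Bo] recently proved $N(I)=O(1/\log(1/|I|))$. He points out the lack of methods for absolute continuity, and raises the problem of treating periodic operators on manifolds. Nachmias [Na] proved that regular hyperbolic tilings have no eigenvalues.

The bound (1.2) fails for $\chi(M)=0$, as the flat strip shows. Theorem A also fails if magnetic fields are allowed, because of Landau levels.

### Outline

If (1.2) fails, a limit of spectral subspaces gives a family of solutions whose Wronskians have an equivariant potential $\phi$ (§3). We multiply these solutions by bounded functions of finite energy, and transfer the resulting equations from $X$ to $M$, twisted by any unitary character (§4). This yields a quadratic identity for $\phi$, which continues analytically to complex characters (§5). For suitable large characters the resolvent on $M$ is small (§6). The identity then forces $\phi$ to be degenerate, which is impossible (§7).

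Several ingredients have predecessors. The commutator estimate in §3 is related to regularity arguments in free probability [CS]. The use of an index on a tree in §4 goes back to Linnell [Li]. Section 6 combines Thomas's idea with the phases of Bukhgeim [Bu] and Guillarmou–Tzou [GT]. The test forms in §7 are Witten's [Wi].

## 2. Tempered representations

Except where Theorem B is concerned, $M$ and $X$ are as in Theorem A. Replacing $M$ by a finite cover preserves $H$ and multiplies $N$ by a constant. So we assume that $M$ is oriented and $\chi(M)\le-2$.

Fix a finite symmetric generating set of $\Gamma$, with word length $|\gamma|$. Let $\lambda_\Gamma$ be the left regular representation. Since $\Gamma$ is a nonabelian free group or an orientable surface group, it has three known properties.

1. It is nonamenable.
2. It has rapid decay [Ha, Jo]: there are $C,\kappa$ such that $\|\lambda_\Gamma(c)\|\le C(1+r)^\kappa\|c\|_{\ell^2}$ whenever $c\in\mathbb C\Gamma$ is supported in $\{|\gamma|\le r\}$.
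3. It embeds in a right-angled Artin group [CW].

A unitary representation $\varpi$ is *tempered* if $\|\varpi(c)\|\le\|\lambda_\Gamma(c)\|$ for all $c\in\mathbb C\Gamma$. Orthogonal representations are complexified when necessary. By Fell absorption, the tensor product of a tempered representation and a unitary one is tempered. We write $(\cdot,\cdot)$ for Hermitian products, and $\langle\cdot,\cdot\rangle$ for real inner products and their bilinear extensions.

A function on $M$ with values in a representation $\rho$ is a function on $X$ satisfying $Y(\gamma p)=\rho(\gamma)Y(p)$. The same convention applies to forms. The space $H^1_0$ consists of the $H^1$ functions vanishing on the whole boundary; it equals $H^1$ if there is no boundary. Uniformly over tempered $\varpi$,
$$\|Y\|_{L^2}\le C\|dY\|_{L^2}\qquad(Y\in H^1(M;\varpi)).\tag{2.1}$$
Indeed, let $v$ be the mean of $Y$ over $\mathcal F$. The Poincaré inequality on a compact connected domain bounds $\|Y-v\|_{L^2(\mathcal F)}$, and $\|\varpi(s)v-v\|$ for each generator $s$, by $C\|dY\|$. Kesten's criterion for nonamenability then bounds $\|v\|$.

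For a function $\xi$ from $\Gamma$ to a Hilbert space $\mathcal H$, put
$$\|\xi\|_*=\sup\{\|c*\xi\|_{\ell^2}:c\in\mathbb C\Gamma,\ \|c\|_{\ell^2}\le1\}.$$

**Lemma 2.1.** *Let $\varpi$ be tempered on $E$, let $K:E\to\mathcal H$ be Hilbert–Schmidt, and let $x(\gamma)=K\varpi(\gamma)^{-1}e$ with $e\in E$. Then*
$$\|x\|_{\ell^2(|\gamma|\le r)}\le C(1+r)^\kappa\|K\|_{HS}\|e\|.$$
*If $\exp(c|\gamma|)\xi\in\ell^2$ for some $c>0$, then $|(x,\xi)|\le\|K\|_{HS}\|e\|\,\|\xi\|_*$.*

*Proof.* First let $\xi$ be finitely supported. In an orthonormal basis of $\mathcal H$ we have $x_i(\gamma)=(e,\varpi(\gamma)v_i)$, with $\sum\|v_i\|^2=\|K\|_{HS}^2$. Thus $(x,\xi)=\sum_i(\varpi(\xi_i)^*e,v_i)$. Moreover,
$$\sum_i\|\varpi(\xi_i)^*e\|^2\le\Big\|\lambda_\Gamma\Big(\sum_i\xi_i\xi_i^*\Big)\Big\|\,\|e\|^2=\|\xi\|_*^2\|e\|^2.$$
This proves the second inequality for such $\xi$. Rapid decay gives $\|\xi\|_*\le C(1+r)^\kappa\|\xi\|_{\ell^2}$ for $\xi$ supported in $\{|\gamma|\le r\}$. The first inequality follows by duality, and the general case of the second by truncation. ∎

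In particular, if $Y\in H^1(M;\varpi)$, then the scalar function $(Y,e)$ has $H^1$ norm at most $C(1+r)^\kappa\|Y\|_{H^1}\|e\|$ on a ball of radius $r$ in $X$.

We say that a smooth function or form $\eta$ on $X$ *decays exponentially* if, for some $c>0$,
$$\sum_\gamma e^{c|\gamma|}\sup_{\gamma B}|\eta|^2<\infty\quad\text{for each compact }B\subset X.$$

**Lemma 2.2.** *Every real smooth $1$-form $\sigma$ with compact support in the interior of $X$ can be written as*
$$\sigma=dF_\sigma+*dY_\sigma,$$
*where $F_\sigma$ is bounded, $Y_\sigma|_{\partial X}=0$, and $Y_\sigma$, $dY_\sigma$, $dF_\sigma$ decay exponentially.*

*Proof.* By (2.1) for the regular representation, the Dirichlet Laplacian on $X$ is bounded below by a positive constant. Solve $d*dY_\sigma=d\sigma$ in $H^1_0(X)$. Agmon's weighted estimate and local elliptic regularity give the decay of $Y_\sigma$ and $dY_\sigma$. The closed form $\sigma-*dY_\sigma$ has a primitive $F_\sigma$, because $X$ is simply connected. Integration along shortest paths shows that $F_\sigma$ is bounded. ∎

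## 3. Consequences of an unbounded density

For $\lambda\in\mathbb R$, let $L:H^1_D\to(H^1_D)'$ be the operator of the form $q(u,w)-\lambda\int uw\,dm$. We also apply it to functions that are only locally in $H^1_D$. The equation $Lu=0$ thus includes the boundary conditions. The group acts by conjugation on the Hilbert–Schmidt operators $HS(E)$ of a representation space $E$.

**Proposition 3.1.** *Suppose that (1.2) fails. Then there are $\lambda\in\mathbb R$, a tempered orthogonal representation $\varpi$ on a real Hilbert space $E\ne0$, and a smooth equivariant map $k:X\to E$ whose values span a dense subspace, with the following properties.*

*(a) Each function $f_e=\langle k,e\rangle$ satisfies $Lf_e=0$.*

*(b) There is a smooth equivariant map $\phi:X\to HS(E)$, with skew-symmetric values and vanishing on $\partial X$, such that*
$$(d\phi)e=*(k\,df_e-f_e\,dk)\qquad(e\in E).\tag{3.1}$$

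*Proof.* We work with real-valued functions.

*The limit.* Let $I$ be bounded. The space $\operatorname{Ran}P_I$ is invariant under $H$. Its elements satisfy $(\Delta+V)u=Hu$ in case (L), and $\Delta u=0$, $\partial_\nu u=Hu$ in case (S). Iterated elliptic regularity gives $\|u\|_{C^j(X)}\le C_j\|u\|_{L^2(m)}$ for all $j$. Hence $u(p)=\langle\tilde k_I(p),u\rangle$ for a smooth equivariant map $\tilde k_I:X\to\operatorname{Ran}P_I$, and
$$N(I)=\int_M\|\tilde k_I\|^2dm<\infty.$$
The translation representation on $\operatorname{Ran}P_I$ is contained in a multiple of $\lambda_\Gamma$, so it is tempered.

Since (1.2) fails, there are intervals $I_n$ converging to a point $\lambda$ with $|I_n|/N(I_n)\to0$. Put $k_n=N(I_n)^{-1/2}\tilde k_{I_n}$. Then $\int_M\|k_n\|^2dm=1$, and $k_n$ satisfies the equations above with $H$ acting on its values, where $H$ is uniformly bounded. The form $q(u,u)+C\int|u|^2dm$ is coercive on $H^1$. So $k_n$ is bounded in $H^1(M)$, and by elliptic regularity in every $C^j$.

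Along a subsequence, the kernels $\langle k_n(p),k_n(p')\rangle$ converge locally smoothly. The limit is invariant and positive semidefinite. It therefore equals $\langle k(p),k(p')\rangle$ for a smooth equivariant map $k$ into an orthogonal representation $(\varpi,E)$, with dense span. We have $\int_M\|k\|^2dm=1$, so $E\neq0$. The inequality $\|\varpi(c)v\|\le\|\lambda_\Gamma(c)\|\|v\|$ passes to the limit for finite combinations $v$ of values of $k$. Hence $\varpi$ is tempered. Finally, $H-\lambda\to0$ in norm on $\operatorname{Ran}P_{I_n}$, which gives (a).

*Vanishing of the flux.* Fix $e=k(p)$ and $e'=k(p')$. Put $f_n=\langle k_n,k_n(p)\rangle$ and $g_n=\langle k_n,k_n(p')\rangle$. These functions lie in $\operatorname{Ran}P_{I_n}$ and have $L^2(m)$ norms $O(N(I_n)^{-1/2})$. For $F=F_\sigma$ and $\lambda_n\in I_n$, (1.1) gives
$$\begin{aligned}\int_X\langle dF,f_ndg_n-g_ndf_n\rangle&=q(Ff_n,g_n)-q(f_n,Fg_n)\\&=\int_XF\big(f_n(H-\lambda_n)g_n-g_n(H-\lambda_n)f_n\big)dm .\end{aligned}$$
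The last expression is $O(|I_n|/N(I_n))$. The functions $f_n,g_n$ are uniformly bounded, and have uniformly polynomial $H^1$ growth by Lemma 2.1. Since $dF$ decays exponentially, we can pass to the limit:
$$\int_X\langle dF_\sigma,f_e\,df_{e'}-f_{e'}df_e\rangle=0.\tag{3.2}$$

*The potential.* Define an $HS(E)$-valued $1$-form $J$ on $M$ by $Je=k\,df_e-f_e\,dk$. Its values are skew-symmetric. The representation on $HS(E)$ is $\varpi\otimes\varpi$, which is tempered. By (2.1), the orthogonal projection of $*J$ onto $dH^1_0(M;HS(E))$ equals $d\phi$ for a unique $\phi\in H^1_0$. By uniqueness, $\phi$ is skew-symmetric.

On $X$, the form $\xi=\langle(*J-d\phi)e,e'\rangle$ has polynomial $L^2$ growth. It is orthogonal to $dw$ for each compactly supported $w\in H^1_0(X)$, as one sees by periodizing $w\,e'\otimes e$. By cutting off, it is orthogonal to $dY_\sigma$. Therefore
$$\int_X\sigma\wedge\xi=\int_XdF_\sigma\wedge*\langle Je,e'\rangle-\int_XdF_\sigma\wedge d\langle\phi e,e'\rangle=0,$$
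by (3.2) and Stokes' theorem. As $\sigma,p,p'$ are arbitrary, $d\phi=*J$. In particular $\phi$ is smooth. ∎

From now on we assume that (1.2) fails, and we fix these data.

**Lemma 3.2.** *There is a nonempty open set of interior points $p$ at which $\langle\phi(p)e,e'\rangle\ne0$ for some $e,e'\perp k(p)$.*

*Proof.* Identify skew-symmetric Hilbert–Schmidt operators with elements of $\Lambda^2E$, so that $d\phi=*(k\wedge dk)$. If $\phi(p)$ vanishes on $k(p)^\perp\times k(p)^\perp$, then $k(p)\wedge\phi(p)=0$. It therefore suffices to show that $k\wedge\phi\not\equiv0$.

Suppose that $k\wedge\phi\equiv0$. Differentiation gives $\partial_ik\wedge\phi=0$. By unique continuation, $k$ does not vanish on any open set.

If $\phi\not\equiv0$, choose a disc on which $k$ and $\phi$ are nonzero. There $\phi$ is decomposable, and its plane contains $k,\partial_1k,\partial_2k$. Hence $\partial_i\phi\in\mathbb R\phi$, so this plane is constant. If $\phi\equiv0$, then $k\wedge dk=0$, so $k$ has constant direction on some disc.

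In both cases $k$ maps a disc into a subspace of dimension at most two. For $e$ orthogonal to this subspace, $f_e\equiv0$ by unique continuation. So $\dim E\le2$. The identity operator is then a nonzero parallel section of $HS(E)$, contradicting (2.1). ∎

## 4. Transferring solutions from the cover to the base

A *system* over a group $G$ is a finite sum $A=\sum_gA_g\otimes g$, where the $A_g:\mathcal H\to\mathcal H'$ are bounded operators between Hilbert spaces. For a unitary representation $\rho$ put $A(\rho)=\sum A_g\otimes\rho(g)$. The system acts on functions $x:G\to\mathcal H$ by
$$(Ax)(\gamma)=\sum_gA_gx(\gamma g).$$
On $\ell^2$ this is $A(R)$, where $R$ is the right regular representation. It commutes with left translations.

Call $A$ *elliptic* if there are $c>0$ and a closed subspace $\mathcal H_0\subset\mathcal H$ of finite codimension such that
$$\|A(\rho)x\|\ge c\|x\|\quad\text{for all unitary }\rho\text{ and all }x\in\mathcal H_0\otimes\rho.$$
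We write $\dim_G$ for the von Neumann dimension. It is faithful, satisfies rank–nullity with closures of ranges, and is unchanged by induction to a larger group [Lü, Ch. 1].

### 4.1. A comparison theorem

**Theorem 4.1.** *Let $G$ be a subgroup of a right-angled Artin group, and let $A$ be an elliptic system over $G$. For every unitary character $\chi$ of $G$,*
$$\dim_G\ker A(R)\le\dim\ker A(\chi).$$

*Proof.* Replacing $A_g$ by $\chi(g)A_g$ preserves ellipticity and the left side, so we may take $\chi=1$. We may also regard $A$ as a system over the ambient right-angled Artin group, which we now call $G$. We use induction on the number of its standard generators. The case of the trivial group is clear.

Remove a generator $t$, and let $G_0$ be generated by the others. Let $G_1\le G_0$ be generated by those that commute with $t$. Then
$$G=\langle G_0,t\mid tg=gt\ \text{ for } g\in G_1\rangle$$
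is an HNN extension. Its Bass–Serre tree has vertex set $G/G_0$, and the edge $\gamma G_1$ runs from $\gamma G_0$ to $\gamma tG_0$.

*Linearization.* Write each $g$ occurring in $A$ as a word $w(g)$ in $G_0\cup\{t^{\pm1}\}$. Introduce an unknown $x_w\in\mathcal H$ for each final segment $w$ of these words, including the empty one. Replace $A$ by the system with components
$$x_{hw}-hx_w\ \ (h\in G_0),\qquad x_{tw}-tx_w,\qquad x_w-tx_{t^{-1}w},\qquad\sum_gA_gx_{w(g)}.$$
The first three families control $x_w-\rho(w)x_\emptyset$ in any unitary representation. So the new system is elliptic, and its kernels are isomorphic to the old ones. We may thus assume that $A=A_0-tA_1$, with $A_0,A_1$ systems over $G_0$.

*A subsystem.* Put $T=R(t)$ and $\mathcal K=\ker A(R)$. Define the left-invariant closed subspaces
$$\mathcal S=\overline{\operatorname{span}}\{1_vx:\ v\in G/G_0,\ x\in\mathcal K\},\qquad\mathcal W=\overline{\operatorname{span}}\{1_\epsilon A_0x:\ \epsilon\in G/G_1,\ x\in\mathcal K\}.$$
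Clearly $\mathcal K\subset\mathcal S$. On functions supported in $\gamma G_1$, the operator $T^{\pm1}$ agrees with left translation by $\gamma t^{\mp1}\gamma^{-1}$. Hence $T\mathcal W=\mathcal W$. The operators $A_0,A_1$ commute with each $1_v$, and $A_1x=T^{-1}A_0x$ on $\mathcal K$. Hence both map $\mathcal S$ into $\mathcal W$.

We claim that $A(R)\mathcal S$ is dense in $\mathcal W$. Suppose that $\eta\in\mathcal W$ is orthogonal to it. For $x\in\mathcal K$, the function $j(\epsilon)=(1_\epsilon A_0x,\eta)$ on the edges is summable. We have
$$A(R)1_vx=(1_v-1_{vt^{-1}})A_0x.$$
The cosets $\epsilon$ contained in $v$ are the edges starting at $v$, and those contained in $vt^{-1}$ are the edges ending at $v$. So $j$ has zero divergence at every vertex. Summing the divergence over all vertices on one side of an edge gives $j=0$ on that edge. Thus $\eta\perp\mathcal W$, which proves the claim.

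*Deformation.* By the Borel functional calculus, $T=e^{iB}$ with $B$ bounded and self-adjoint. The operators $e^{isB}$ preserve $\mathcal W$, and commute with $R(G_1)$ and with left translations. Keeping $R$ on $G_0$ and sending $t$ to $e^{isB}$ therefore defines a unitary representation of $G$. We obtain a norm-continuous family
$$Q_s=A_0-e^{isB}A_1:\mathcal S\to\mathcal W\qquad(0\le s\le1).$$
By ellipticity, $Q_s$ is uniformly bounded below on $\mathcal S_0=\mathcal S\cap\ell^2(G;\mathcal H_0)$. The number $d=\dim_G(\mathcal S/\mathcal S_0)$ is finite. The projection onto $Q_s\mathcal S_0$ is norm-continuous in $s$, so $d'=\dim_G(\mathcal W/Q_s\mathcal S_0)$ does not depend on $s$.

The induced map $\mathcal S/\mathcal S_0\to\mathcal W/Q_s\mathcal S_0$ has kernel isomorphic to $\ker Q_s$. At $s=1$ it has dense range. Hence
$$\dim_G\mathcal K=d-d'\le\dim_G\ker Q_0\le\dim_{G_0}\ker(A_0-A_1)(R_{G_0}).$$
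The system $A_0-A_1$ is elliptic over $G_0$, since representations of $G_0$ extend to $G$ by $t\mapsto1$. By the induction hypothesis, the right side is at most $\dim\ker A(1)$. ∎

### 4.2. Solutions that are not square-summable

A function $F:\Gamma\to\mathbb R$ has *finite energy* if $\sum_{\gamma,s}|F(\gamma s)-F(\gamma)|^2<\infty$, where $s$ runs over the generators.

**Lemma 4.2.** *Let $A$ be a system over $\Gamma$. Let*
$$x(\gamma)=F(\gamma)K\varpi(\gamma)^{-1}e+x'(\gamma),\tag{4.1}$$
*where $F$ is bounded and of finite energy, $K$ is Hilbert–Schmidt, $\varpi$ is tempered, and $x'\in\ell^2$. If $y=Ax$ belongs to $\ell^2$, then $y\in\overline{\operatorname{Ran}A(R)}$.*

*Proof.* We may assume that $x'=0$.

*A cutoff.* Let $\mathcal B$ be the real Hilbert space of finite-energy functions modulo constants. Let $\mathbf b(\gamma)\in\mathcal B$ represent the functional $f\mapsto f(\gamma)-f(1)$. Cauchy–Schwarz along a geodesic gives $\|\mathbf b(\gamma)\|^2\le|\gamma|$. The map $\mathbf b$ is a cocycle for left translation, so it is the orbit of $0$ under an affine isometric action on $\mathcal B$.

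For $\varepsilon>0$, the Gaussian kernel on $\mathcal B$ is positive definite by Schoenberg's theorem. Write
$$e^{-\varepsilon\|v-w\|^2}=\langle\Omega_v,\Omega_w\rangle.$$
The affine action induces an orthogonal representation $\rho_\varepsilon$ on the closed span of the $\Omega_v$, with $\rho_\varepsilon(\gamma)\Omega_0=\Omega_{\mathbf b(\gamma)}$. The vector $\dot\Omega=\frac{d}{ds}\big|_{s=0}\Omega_{sF}$ has norm $\sqrt{2\varepsilon}\,\|F\|_{\mathcal B}$. With $\zeta_\varepsilon(\gamma)=e^{-\varepsilon\|\mathbf b(\gamma)\|^2}$, differentiation of the kernel gives
$$F(\gamma)\zeta_\varepsilon(\gamma)=\big\langle\rho_\varepsilon(\gamma)\Omega_0,\ F(1)\Omega_0+\dot\Omega/(2\varepsilon)\big\rangle.$$
Apply Lemma 2.1 to $\varpi\otimes\rho_\varepsilon$. For $\varepsilon\le1$ and $\xi$ as in that lemma, we get
$$|(\zeta_\varepsilon x,\xi)|\le C\varepsilon^{-1/2}\|\xi\|_*.\tag{4.2}$$

*The cokernel.* Write $A$ for $A(R)$, and let $\mathcal D=\begin{pmatrix}0&A^*\\A&0\end{pmatrix}$. For a finitely supported $\varphi:\Gamma\to\mathcal H'$ and small $\delta>0$, put
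$$\binom{\xi_\delta}{\eta_\delta}=-i\delta(\mathcal D-i\delta)^{-1}\binom0\varphi.$$
Then $A^*\eta_\delta=i\delta\xi_\delta$. As $\delta\to0$, the vector $\eta_\delta$ converges to the projection of $\varphi$ onto $\ker A^*$. It suffices to prove that $(y,\eta_\delta)\to0$.

The operator $\delta(\mathcal D-i\delta)^{-1}$ is a contraction commuting with left translations, so $\|\xi_\delta\|_*\le\|\varphi\|_*$. For small fixed $c>0$, conjugation by $e^{c\delta|\gamma|}$ changes $\mathcal D$ by at most $\delta/2$ in norm. This gives the Combes–Thomas bound
$$\|e^{c\delta|\gamma|}\xi_\delta\|+\|e^{c\delta|\gamma|}\eta_\delta\|\le C.$$
Since $x$ has polynomial $\ell^2$ growth, we may sum by parts to get $|(y,\eta_\delta)|=\delta|(x,\xi_\delta)|$.

Fix an integer $n\ge2\kappa$. The function $1-(1-\zeta_\varepsilon)^n$ is a fixed linear combination of $\zeta_\varepsilon,\zeta_{2\varepsilon},\dots,\zeta_{n\varepsilon}$. Also $0\le1-\zeta_\varepsilon\le\varepsilon|\gamma|$. By (4.2) and Lemma 2.1,
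$$|(x,\xi_\delta)|\le C\varepsilon^{-1/2}+C\varepsilon^n\big\||\gamma|^ne^{-c\delta|\gamma|}x\big\|_{\ell^2}\le C\varepsilon^{-1/2}+C\varepsilon^n\delta^{-n-\kappa}.$$
Taking $\varepsilon=\delta^{3/2}$ gives $|(y,\eta_\delta)|\le C\delta^{1/4}$. ∎

**Corollary 4.3.** *In Lemma 4.2, suppose that $A$ is elliptic and $y$ is finitely supported. If $\chi$ is a unitary character and $A(\chi)$ is injective, then $\sum_\gamma\chi(\gamma)^{-1}y(\gamma)\in\operatorname{Ran}A(\chi)$.*

*Proof.* Add one scalar unknown, by setting $\hat A=\big(A,\ \sum_\gamma y(\gamma)\otimes\gamma^{-1}\big)$ on $\mathcal H\oplus\mathbb C$. This system is elliptic with the same $\mathcal H_0$. Its new column sends $\delta_1$ to $y$. By Lemma 4.2 and left invariance, the ranges of $\hat A(R)$ and $A(R)$ have the same closure.

Apply rank–nullity modulo $\ell^2(\Gamma;\mathcal H_0)$ and its closed image. This gives $\dim_\Gamma\ker\hat A(R)=\dim_\Gamma\ker A(R)+1$. By Theorem 4.1, $\hat A(\chi)$ has a nonzero kernel vector. Its scalar coordinate is nonzero, because $A(\chi)$ is injective. ∎

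### 4.3. Differential equations as systems

Consider functions $\mathbf u$ on $X$ with values in a fixed unitary representation, and write $\gamma\cdot\mathbf u$ for the natural action of $\Gamma$ on them. Let $\mathbf H$ be an $H^1$ space of such functions, possibly with Dirichlet conditions. Let $\mathcal P:\mathbf H\to\mathbf H'$ be a bounded equivariant differential operator, where $\mathbf H'$ is a sum of $L^2$ spaces and duals of $H^1$ spaces.

Choose $\vartheta\in C^\infty_c(X)$ whose translates sum to $1$, and a bounded Lipschitz neighbourhood $U$ of its support. Put $\mathcal H=\mathbf H(U)$. For $x:\Gamma\to\mathcal H$ define
$$\hat x=\sum_\gamma\gamma\cdot(\vartheta x(\gamma)),\qquad(Ax)(\gamma)=\Big(x(\gamma)-(\gamma^{-1}\cdot\hat x)|_U,\ \ \vartheta\,(\gamma^{-1}\cdot\mathcal P\hat x)\Big).$$
This is a system, since only finitely many translates of $U$ meet $U$. It has the following properties.

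* A function $\mathbf u$ on $X$ gives $x(\gamma)=(\gamma^{-1}\cdot\mathbf u)|_U$, with $\hat x=\mathbf u$. If $r=\mathcal P\mathbf u$ has compact support, then $y=Ax$ is finitely supported.
* The kernel of $A(\rho)$ is the space of solutions of $\mathcal P\mathbf u=0$ on $M$, twisted by $\rho$.
* The conclusion of Corollary 4.3 says that $\mathcal P\mathbf u_\chi=\sum_\gamma\chi(\gamma)\,\gamma\cdot r$ has a solution on $M$, twisted by $\chi$.

Suppose that on $M$, uniformly over all unitary twists $\rho$,
$$\|\mathbf u\|_{\mathbf H}\le C\big(\|\mathcal P\mathbf u\|_{\mathbf H'}+\|u\|_{L^2}\big),\tag{4.3}$$
where $u$ is a component of $\mathbf u$ that is scalar-valued before twisting. Then $A$ is elliptic. Indeed, (4.3) bounds $\|x\|$ by a constant times the sum of $\|A(\rho)x\|$ and the $L^2(U)$ norm of that component of $x$. By Rellich's theorem, the inclusion $H^1(U)\to L^2(U)$ has arbitrarily small norm on a suitable subspace of finite codimension. This remains true after tensoring with $\rho$.

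**Proof of Theorem B.** This construction applies to any normal covering, in any dimension. Take $\mathcal P=L$, with $\lambda$ the given eigenvalue. Then (4.3) is Gårding's inequality. An $L^2$ eigenfunction lies in $H^1_D(X)$, and so gives a nonzero element of $\ker A(R)$. Theorem 4.1 gives $\ker A(1)\ne0$. ∎

## 5. A quadratic identity

We return to the data of Proposition 3.1 and complexify $E$. Let $\alpha$ be a smooth real closed and coclosed $1$-form on $M$. For $z\in\mathbb C$ put $d_z=d+z\,\alpha\wedge$. Define $L_z:H^1_D(M)\to H^1_D(M)'$ by replacing $\langle du,dw\rangle$ with $\langle d_zu,d_{-z}w\rangle$ in the bilinear form of $L$. This is a holomorphic family of Fredholm operators of index zero. Multiplication by $\exp(z\int\alpha)$ identifies $L_z$ with $L$ twisted by a character, which is unitary when $z$ is imaginary.

For $z=\tau+is$ and $Y\in H^1_0(M;\varpi)$,
$$\|d_zY\|^2=\|d_{is}Y\|^2+\tau^2\|\alpha Y\|^2\ge c_s\|Y\|_{H^1}^2,\qquad c_s>0.\tag{5.1}$$
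The cross term $\tau\int\langle\alpha,d\|Y\|^2\rangle$ vanishes because $\alpha$ is coclosed. The inequality follows from (2.1) for $\varpi$ twisted by a unitary character.

By duality, the map
$$d_z:L^2(M;T^*M\otimes\varpi)\to H^1_0(M;\varpi)'$$
is surjective. For fixed $s$ it has a right inverse bounded uniformly in $\tau$. Let $Z_z$ be its kernel. For an $E$-valued $1$-form $a$, write $k\cdot a$ for the scalar $1$-form obtained by pairing with $k$, and put
$$\ell_{z,a}(w)=\int\langle a,\ k\,d_{-z}w-w\,dk\rangle\qquad(w\in H^1_D).$$

**Proposition 5.1.** *If $L_z$ is invertible, $a\in Z_z$ and $b\in Z_{-z}$, then*
$$\int_M\langle b\wedge\phi a\rangle=\int_M\langle k\cdot a,k\cdot b\rangle-\ell_{-z,b}\big(L_z^{-1}\ell_{z,a}\big).\tag{5.2}$$

*Proof.* *An elliptic system.* Given an $E$-valued $1$-form $\boldsymbol\sigma$, consider a scalar unknown $u\in H^1_D$ and $E$-valued unknowns $Y,\Theta\in H^1_0$. With $a=\boldsymbol\sigma-*dY$, impose
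$$da=0,\qquad Lu=\ell_{0,a},\qquad d\Theta=\phi a+*(k\,du-u\,dk)-k\,{*}(k\cdot a).\tag{5.3}$$
These equations have the form $\mathcal P(Y,u,\Theta)=r$, where $r$ depends linearly, locally and equivariantly on $\boldsymbol\sigma$.

Twist by any unitary representation. The first equation and (2.1) control $\|Y\|_{H^1}$. The second equation and Gårding's inequality then control $\|u\|_{H^1}$ up to $\|u\|_{L^2}$. The third equation and (2.1) then control $\|\Theta\|_{H^1}$. So (4.3) holds, and the associated system $A$ is elliptic. The same triangular argument shows that $A(\chi)$ is injective whenever $L$ twisted by $\chi$ is injective.

*A solution on $X$.* Take $\boldsymbol\sigma=\sigma\otimes e$, with $\sigma$ as in Lemma 2.2, and put $F=F_\sigma$. Set
$$Y=Y_\sigma e,\qquad u=Ff_e,\qquad\Theta=F\phi e.$$
Then $a=dF\otimes e$ is closed. The second equation in (5.3) follows from $Lf_e=0$ and
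$$q(Ff_e,w)=q(f_e,Fw)+\int\langle dF,f_e\,dw-w\,df_e\rangle.$$
The third follows from (3.1) and
$$k\,du-u\,dk=F(k\,df_e-f_e\,dk)+k\,(k\cdot a).$$
The function on $\Gamma$ associated with $(Y,u,\Theta)$ has the form (4.1). Its scalar factor is $F(\gamma o)$ for a base point $o$, and
$$Ke=(0,\langle k,e\rangle,\phi e)|_U.$$
This operator is Hilbert–Schmidt, with squared norm $\|k\|^2_{H^1(U)}+\|\phi\|^2_{H^1(U;HS)}$. The remainder is in $\ell^2$, and the scalar factor has finite energy, because $Y_\sigma$, $dY_\sigma$ and $dF$ decay exponentially.

*Imaginary $z$.* Let $z$ be imaginary, with $L_z$ invertible. By Corollary 4.3, the twisted equations (5.3) can be solved on $M$ when $\boldsymbol\sigma$ is the twisted periodization of $\sigma\otimes e$. We obtain $a\in Z_z$, $u=L_z^{-1}\ell_{z,a}$ and $\Theta\in H^1_0$ with
$$d_z\Theta=\phi a+*(k\,d_zu-u\,dk)-k\,{*}(k\cdot a).$$
For $b\in Z_{-z}$ we have $\int\langle b\wedge d_z\Theta\rangle=0$, and this is (5.2).

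Here $a=\boldsymbol\sigma-*d_zY$ is the orthogonal projection of $\boldsymbol\sigma$ onto $Z_z$. The periodizations span a dense subspace of $L^2$, so these forms $a$ span a dense subspace of $Z_z$. Hence (5.2) holds for all $a\in Z_z$.

*Complex $z$.* If some $L_z$ is invertible, the analytic Fredholm theorem shows that $L_z^{-1}$ is holomorphic off a discrete set. Let $S$ be a right inverse of $d_{z_0}$ on $1$-forms. Near $z_0$, the operator $1-S(d_zS)^{-1}d_z$ is a holomorphic projection onto $Z_z$. So (5.2) is locally equivalent to the vanishing of a holomorphic family of bilinear forms. The complement of the discrete set is connected, and the identity theorem completes the proof. ∎

## 6. A resolvent estimate on the compact surface

If $M$ is closed, let $\Sigma=M$, and let $\mathcal R$ be the space of real harmonic $1$-forms on $\Sigma$. Otherwise let $\Sigma$ be the Schottky double of $M$, with its antiholomorphic involution $\iota$, and let $\mathcal R$ consist of the $\iota$-invariant real harmonic $1$-forms. In both cases $\dim\mathcal R\ge3$, because $\chi(M)\le-2$.

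Call a nonzero $\alpha\in\mathcal R$ *admissible* if the holomorphic form $\omega=\alpha+i{*}\alpha$ has only simple zeros, and all periods of $*\alpha$ lie in $2\pi\mathbb Z$.

**Lemma 6.1.** *The zeros of admissible forms are dense in $M$.*

*Proof.* The canonical system has no base points. By Bertini's theorem, the holomorphic forms with a multiple zero lie in a proper algebraic subset. The forms $\omega$ coming from $\mathcal R$ fill either the whole space of holomorphic forms or a real form of it. So having simple zeros is an open dense condition in $\mathcal R$.

The classes $[*\alpha]$ fill $H^1(\Sigma;\mathbb R)$ or the $(-1)$-eigenspace of $\iota^*$. Rational classes are dense in both. Hence the multiples of admissible forms are dense in $\mathcal R$.

Given an interior point $p$, some nonzero $\alpha\in\mathcal R$ vanishes at $p$, since $\dim\mathcal R\ge3$. By Hurwitz's theorem, nearby forms have zeros near $p$. ∎

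**Proposition 6.2.** *Let $\alpha$ be admissible. There are $s\in\mathbb R$ and a sequence $\tau\to\infty$ along which $L_z$, with $z=\tau+is$, is invertible and*
$$\|L_z^{-1}\|_{L^2\to L^2}\to0,\qquad\|L_z^{-1}\|_{(H^1_D)'\to H^1_D}=O(\tau^4).$$

*Proof.* Let $\mu$ be area plus boundary length. We will prove the following statement for $u\in H^1_D$:
$$\int\langle d_zu,d_{-z}w\rangle=\int rw\,d\mu\ \text{ for all }w\in H^1_D\quad\Longrightarrow\quad\|u\|_{L^2(\mu)}\le o(1)\|r\|_{L^2(\mu)}.\tag{6.1}$$
The remaining terms of $L_z$ are bounded on $L^2(\mu)$ and can be absorbed. So (6.1) gives injectivity, hence invertibility, and the first estimate. For the second, let $t=C\tau^2$ with $C$ large. Then $Q=(L_z+t)^{-1}:(H^1_D)'\to H^1_D$ is uniformly bounded by coercivity, and $L_z^{-1}=Q+tQ^2+t^2QL_z^{-1}Q$.

*Passing to $\Sigma$.* If $M$ has boundary, glue the trivial line bundles on its two copies, with sign $-1$ along $\partial_DM$ and $+1$ along the rest of the boundary. Extend $u,r,\mu$ by copying them. A test section is a pair $(w_1,w_2)$ with $w_1+w_2\in H^1_D$, so the equation in (6.1) holds on $\Sigma$. If $M$ is closed, use the trivial bundle.

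Call this bundle $\mathcal L$, and give it the flat unitary connection $d+is\alpha$. Since $\alpha$ has a nonzero period, we can choose $s$ so that the holonomy is nontrivial. Let $\partial$ be the $(1,0)$ part of the connection, and fix a smooth conformal metric on $\Sigma$.

The operator $\partial$, from $H^1$ sections to $L^2$ forms of type $(1,0)$, is injective with closed range. The orthogonal complement of its range is the finite-dimensional space $\mathcal O$ of holomorphic $\mathcal L$-valued $1$-forms. Let $\mathcal G$ be the inverse of $\partial$ on its range, extended by zero on $\mathcal O$. We regard $\mathcal G$ as a map into $L^2(\mu)$. It is then compact.

*Rewriting the equation.* Write $*\alpha=d\psi$, where $\psi:\Sigma\to\mathbb R/2\pi\mathbb Z$. Then $\alpha^{1,0}=i\partial\psi$. The critical points of $\psi$ are the zeros of $\omega$, and they are nondegenerate saddles. By recurrence, there are integers $\tau\to\infty$ such that $\mathbf e=e^{2i\tau\psi}$ tends to $1$ at every critical point.

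By Stokes' theorem, $\int d_zu\wedge d_{-z}\bar w=0$. So the $(1,0)$ and $(0,1)$ parts of $d_zu$ contribute equally to the equation in (6.1). Put $v=e^{i\tau\psi}u$ and $r'=\frac12e^{-i\tau\psi}r$. Using the conjugate of $e^{i\tau\psi}w$ as test section, we find
$$(\bar{\mathbf e}\,\partial v,\partial w)=(r',w)_{L^2(\mu)}\quad\text{for all }w.$$
Hence $\bar{\mathbf e}\,\partial v=h+\mathcal G^*r'$ for some $h\in\mathcal O$. Since $v=\mathcal G\partial v$ and $\partial v\perp h$,
$$v=\mathcal G\mathbf eh+\mathcal G\mathbf e\,\mathcal G^*r',\qquad(\mathbf eh,h)=-(r',\mathcal G\bar{\mathbf e}h).\tag{6.2}$$
We need three estimates. The last two are uniform in $h\in\mathcal O$.

(i) $\|\mathcal G\mathbf e\,\mathcal G^*\|\to0$. Indeed, multiplication by $\mathbf e$ tends weakly to zero by the Riemann–Lebesgue lemma, and $\mathcal G$ is compact.

(ii) $\|\mathcal G\mathbf e^{\pm1}h\|=o(\tau^{-1/2})\|h\|$. We treat the plus sign, with $\|h\|=1$; the other sign is the same. Let $\varrho$ be the distance to the critical set, and put
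$$g=\frac{(h,\partial\psi)_{\rm pt}}{i(1+2\tau|\partial\psi|^2)},$$
where the product is taken pointwise. As $|\partial\psi|\asymp\varrho$, we have $\mathbf eh=\partial(\mathbf eg)+\eta$ with
$$|g|\le\frac{C\varrho}{1+\tau\varrho^2},\qquad|\eta|\le\frac{C}{1+\tau\varrho^2}.$$
The functions $\sqrt\tau\,g$ are bounded and tend to zero pointwise, hence in $L^2(\mu)$. The forms $\sqrt\tau\,\eta$ are bounded in $L^2(\Sigma)$ and tend to zero almost everywhere, hence weakly. By compactness, $\sqrt\tau\,\mathcal G\eta\to0$. Since $\mathcal G\mathbf eh=\mathbf eg+\mathcal G\eta$, this proves (ii).

(iii) $|(\mathbf eh,h)|\ge c\tau^{-1}\|h\|^2$ for large $\tau$ in our sequence. All Hessians of $\psi$ have signature zero, so stationary phase gives
$$(\mathbf eh,h)=\tau^{-1}\sum_{\omega(p)=0}c_p\,\mathbf e(p)|h(p)|^2+O(\tau^{-2})\|h\|^2,\qquad c_p>0.$$
Here $\mathbf e(p)\to1$. If $h$ vanishes at all zeros of $\omega$, then $h/\omega$ is a holomorphic section of a nontrivial flat unitary line bundle, so $h=0$. Thus $\sum c_p|h(p)|^2$ is positive definite on $\mathcal O$, which proves (iii).

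The second equation of (6.2), with (ii) and (iii), gives $\|h\|\le o(\tau^{1/2})\|r'\|$. The first equation, with (i) and (ii), then gives $\|v\|\le o(1)\|r'\|$. This is (6.1). ∎

## 7. Proof of Theorem A

Suppose that (1.2) fails. By Lemmas 3.2 and 6.1, there are an admissible $\alpha$, an interior zero $p$ of its lift to $X$, and vectors $e,e'\perp k(p)$ such that
$$\langle\phi(p)e,e'\rangle\ne0.\tag{7.1}$$
Identify a small disc around $p$ with its image in $M$. Choose a holomorphic coordinate $x=x_1+ix_2$ on it with $\omega=x\,dx$. Then $\alpha=d\varphi$, where $\varphi=(x_1^2-x_2^2)/2$. Let $\vartheta$ be a cutoff supported in the disc and equal to $1$ near $p$. For $z=\tau+is$ as in Proposition 6.2, put
$$a_0=\vartheta\sqrt\tau\,\exp(-z\varphi-\tau x_2^2)\,dx_2\otimes e,\qquad b_0=\vartheta\sqrt\tau\,\exp(z\varphi-\tau x_1^2)\,dx_1\otimes e'.$$
Both scalar coefficients have modulus $\vartheta\sqrt\tau\exp(-\tau|x|^2/2)$.

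The forms $d_za_0$ and $d_{-z}b_0$ are supported where $d\vartheta\ne0$, so they are exponentially small in $\tau$. By the uniform right inverses from (5.1), there are $a\in Z_z$ and $b\in Z_{-z}$ exponentially close to $a_0$ and $b_0$ in $L^2$. Each term of (5.2) is a bilinear form of norm $O(\tau^6)$ on $L^2\times L^2$, by Proposition 6.2. Therefore
$$\int\langle b_0\wedge\phi a_0\rangle=\int\langle k\cdot a_0,k\cdot b_0\rangle-\ell_{-z,b_0}\big(L_z^{-1}\ell_{z,a_0}\big)+o(1).\tag{7.2}$$

The left side is
$$\int\vartheta^2\,\tau \exp(-\tau|x|^2)\,\langle\phi e,e'\rangle\,dx_1dx_2\longrightarrow\pi\,\langle\phi(p)e,e'\rangle.$$

Since $e,e'\perp k(p)$, we have $|f_e|+|f_{e'}|\le C|x|$. So the first term on the right of (7.2) is $O(1/\tau)$.

For the second term, write $a_0=\hat a\otimes e$. Integration by parts shows that $\ell_{z,a_0}$ is integration against the function
$$d^*(f_e\hat a)-z\langle\alpha,f_e\hat a\rangle-\langle\hat a,df_e\rangle.$$
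As $|\alpha|+|f_e|\le C|x|$, this function is bounded by $C(1+\tau|x|^2)\sqrt\tau\exp(-\tau|x|^2/2)$. Its $L^2$ norm is therefore bounded uniformly in $\tau$. The same holds for $\ell_{-z,b_0}$. So the second term on the right of (7.2) is $O(\|L_z^{-1}\|_{L^2\to L^2})$, which tends to zero by Proposition 6.2.

Thus $\langle\phi(p)e,e'\rangle=0$, contradicting (7.1). This proves (1.2), and with it Theorem A. ∎
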